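\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\Ag}{\mathcal A}
\newcommand{\Hg}{\mathcal H}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\SL}{SL}

\numberwithin{equation}{section}

\title{On the infinite families of CM hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we determine, up to a finite set in each genus $g\geq3$, the hyperelliptic curves whose Jacobian is simple and has complex multiplication. They lie in exactly two families: Weng's curves $y^2=x^7+ax^5+bx^3+cx$ of genus $3$, and one family of genus $4$ parametrized by a Shimura curve of Mumford type.

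As a consequence, with finitely many exceptions, a sextic CM field is the endomorphism algebra of a hyperelliptic Jacobian if and only if it contains $\Q(i)$, and the Shioda invariants of odd degree of a CM hyperelliptic curve of genus $3$ are zero.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec:Intro}

Every imaginary quadratic field is the endomorphism algebra of an elliptic curve. To find such a curve one evaluates the modular function $j$ at a point of the field, and this is the starting point of the CM method. In higher genus a CM field still gives period matrices, but they need not belong to curves of the kind one wants to construct. We study when they belong to hyperelliptic curves.

We work over $\C$ and count curves up to isomorphism. As in \cite{DIS}, a \emph{CM curve} is a smooth projective curve whose Jacobian is \emph{simple} and has complex multiplication. We write $\Hg_g\subset\Ag_g$ for the locus of Jacobians of smooth hyperelliptic curves in the moduli space of principally polarized abelian varieties (p.p.a.v.).

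\subsection{Genus $2$ curves}
A simple p.p.a.v.\ of dimension $2$ is a hyperelliptic Jacobian. So nothing new happens here, and the CM curves are dense in $\Hg_2$.

\subsection{Genus $3$ curves}
The closure of $\Hg_3$ is the divisor where an even theta constant vanishes \cite{Igusa67}, and there is no evident reason for a CM point to lie on it. Weng \cite{Weng} found a sufficient condition: if the CM order contains $i$, then the curve is hyperelliptic, of the form
\begin{equation}\label{eq:Weng}
y^2=x^7+ax^5+bx^3+cx.
\end{equation}
An algorithm for arbitrary sextic CM fields is given in \cite{BILV}, and Lorenzo Garc\'ia \cite{LG} provides modular expressions for the invariants needed to certify its output. This leaves open which fields give a hyperelliptic curve at all.

Dina, Ionica and Sijsling \cite{DIS} tested the maximal orders of $547{,}156$ fields numerically. They found $3{,}422$ fields with a hyperelliptic curve, and only $19$ of these do not contain $i$. For $14$ fields they found both a hyperelliptic and a non-hyperelliptic curve, and their data suggest that there may be no others. We prove that both kinds of exceptional fields are finite in number.

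\subsection{Curves of higher genus}
Coleman conjectured that in each genus $g\geq4$ only finitely many Jacobians have complex multiplication. There are counterexamples for $g\leq7$, see \cite{MO}. For hyperelliptic curves finiteness is known when $g\geq8$, by Lu--Zuo \cite{LZ} and Moonen \cite{Moonen}. A recent preprint of Chen \cite{Chen} treats all curves of genus $g\geq1000$.

In the other direction, Bouchet, Hanselman, Pieper and Schiavone \cite{BHPS} showed that the Jacobians of the genus $4$ curves
\begin{equation}\label{eq:BHPS}
\begin{split}
y^2={}&\left(t-\tfrac{27}{16}\right)x^{10}-\tfrac{567}{64}x^9-\tfrac{189}{4}tx^8-\left(84t^2+\tfrac{189}{4}t\right)x^7-189t^2x^6\\
&-\tfrac{189}{2}t^2x^5+84t^3x^4+108t^3x^3-28t^4x
\end{split}
\end{equation}
trace out one of the Shimura curves of Mumford \cite{Mumford}, attached to the triangle group $(2,3,7)$. Our main result says that there is no third family.

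\begin{theorem}\label{main}
Let $g\geq3$. All but finitely many CM hyperelliptic curves of genus $g$ satisfy one of the following:
\begin{enumerate}
\item[(i)] $g=3$ and the curve is of the form \eqref{eq:Weng};
\item[(ii)] $g=4$ and the curve is of the form \eqref{eq:BHPS}.
\end{enumerate}
Each of the two families contains infinitely many CM curves.
\end{theorem}

The finiteness comes from the Andr\'e--Oort theorem \cite{Tsimerman}, and we do not bound the exceptional sets. Our task is to classify the special subvarieties which that theorem produces.

\subsection{Outline}
In Section~\ref{Sec:Periods} we recall what we need about periods. In Section~\ref{Sec:Special} we show by a local argument that only two kinds of special subvarieties can occur: Picard modular surfaces in genus $3$, and certain compact Shimura curves. In Section~\ref{Sec:genus3} we prove that there is only one such surface, see Theorem~\ref{surface}, by expanding a theta constant at a product of three elliptic curves.

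The curves take more work. In Section~\ref{Sec:Fibers} we show that they have $g=4$ and we describe their singular fibers. In Section~\ref{Sec:genus4} we deduce that certain absolute invariants are constant. This gives differential equations which determine a singular fiber completely, and with it the Shimura curve, see Theorem~\ref{curve}. We prove Theorem~\ref{main} and give its consequences for the CM method in Section~\ref{Sec:CM}.

\section{Periods of hyperelliptic curves}\label{Sec:Periods}

\subsection{Disc coordinates}\label{SubSec:disc}
Fix $\tau_0$ in the Siegel space $\mathbb H_g$, with p.p.a.v.\ $A$, and put $H=H^1(A,\R)$ and $V=H^{1,0}(A)$. The space $H^{1,0}$ at any other point is the graph of a map $Z:V\to\bar V$. The polarization identifies $Z$ with a symmetric bilinear form on $V$, which we call the \emph{disc coordinate}. Tangent vectors at $\tau_0$ are symmetric forms too. When we write them as matrices, the basis is orthonormal for the Hodge metric.

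We use the following standard facts, see \cite{Satake,MO}. Let $S$ be a special subvariety, with generic Mumford--Tate group $G$. In disc coordinates centered at one of its points, the symmetric domain of $S$ is an open subset of its tangent space $T$. The space $T$ is stable under $(\xi,\eta,\zeta)\mapsto\xi\bar\eta\zeta+\zeta\bar\eta\xi$, and it generates the non-compact part of the Lie algebra of $G^{\rm der}_\R$. No $\Q$-simple factor of $G^{\rm der}$ is compact. If $T=\C\xi$, then
\begin{equation}\label{eq:dec}
H=(\LL\otimes U)\oplus H_0 .
\end{equation}
Here $\LL$ is the standard representation of the non-compact factor $\SL_2(\R)$, $U$ is a Euclidean space of Hodge type $(0,0)$ and dimension $\operatorname{rank}\xi$, and $\SL_2(\R)$ acts trivially on $H_0$.

\subsection{Theta constants}
For a characteristic $m$ put $y_0=\operatorname{Im}\tau_0$ and
$$\Theta(z)=\exp\left(\tfrac\pi2 z^ty_0^{-1}z\right)\vartheta[m](z,\tau_0).$$
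A symmetric form $\xi$ on $V$ defines the operator $\xi(\partial)=\sum\xi(dz_j,dz_k)\partial_j\partial_k$.

\begin{lemma}\label{heat}
If the theta constant $\vartheta[m]$ vanishes on the line $Z=t\xi$, then $\xi(\partial)^k\Theta(0)=0$ for all $k\geq0$.
\end{lemma}

\begin{proof}
The heat equation gives $\vartheta[m](0,\tau_0+M)=\exp(M(\partial)/4\pi i)\,\vartheta[m](z,\tau_0)|_{z=0}$. By the formula for a product of Gaussians, this equals
$$\det\left(1+(2iy_0)^{-1}M\right)^{-1/2}\exp(Z(\partial)/4\pi i)\,\Theta(z)|_{z=0},\qquad Z=M\left(1+(2iy_0)^{-1}M\right)^{-1},$$
as a power series in $M$. This $Z$ is the disc coordinate, up to a constant factor.
\end{proof}

\subsection{Families of hyperelliptic curves}\label{SubSec:Rauch}
Let $S_k$ be the space of polynomials of degree at most $k$, seen as binary forms of degree $k$. For a curve $y^2=f(x)$ with $f\in S_{2g+2}$ we identify $a\in S_{g-1}$ with $a\,dx/y\in V$. Let $f$ depend on a parameter $t$. We write a dot for $\partial_t$ and a prime for $\partial_x$. By Rauch's variational formula, the derivative of the period map is, up to a fixed constant, the form $(a,b)\mapsto\xi(ab)$, where
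\begin{equation}\label{eq:Rauch}
\xi(a)=\frac12\sum_{f(e)=0}\frac{a(e)\,\dot e}{f'(e)},\qquad a\in S_{2g-2},
\end{equation}
in a coordinate in which all roots are finite. The kernel of $\dot f\mapsto\xi$ consists of the infinitesimal changes of model. It is spanned by $f$, $f'$, $xf'$ and $x^2f'-(2g+2)xf$.

If the form $\xi(ab)$ is non-zero and has a kernel of dimension $k\geq1$, then this kernel is $\Pi\cdot S_{k-1}$ for some $\Pi\in S_{g-k}$. This is Sylvester's theorem on apolarity, see \cite[Section 1.3]{IK}.

\section{Special subvarieties of the hyperelliptic locus}\label{Sec:Special}

We call a special subvariety of $\Ag_g$ \emph{hyperelliptic} if it has positive dimension, lies in the closure of $\Hg_g$ and meets $\Hg_g$. From now on $g\geq3$. The next argument is close to Pirola's proof of the rigidity of hyperelliptic curves in an abelian variety \cite{Pirola}.

\begin{lemma}\label{rank}
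Let $\xi\neq0$. If the points $Z=t\xi$ are hyperelliptic Jacobians for all small $t$, then $\xi$ has rank at least $g-1$.
\end{lemma}

\begin{proof}
Let $V_0=\ker\xi$. Its elements are holomorphic differentials with constant periods along the line, and $V_0$ is the kernel of the derivative of the period map for every $t$. Choose a model with finite roots. For $a\in V_0$ let $u_a=\int a\,dx/y$, starting from a Weierstrass point.

The function $\dot u_a$ is single-valued and odd, and its only poles are at most simple poles at the Weierstrass points. So $\dot u_a=\rho_a/y$ with $\rho_a\in S_{g+1}$, and the local expansion at a root $e$ gives $\rho_a(e)=-a(e)\dot e$. For $a,b\in V_0$ the polynomial $a\rho_b-b\rho_a\in S_{2g}$ then has $2g+2$ roots, so it is zero. Hence the map $(x,t)\mapsto(u_a)_a\in V_0^*$ has rank one, and its image is locally a fixed curve.

Suppose that $\dim V_0\geq2$. The tangent direction of the fixed curve is $(a(x))_a\in\mathbb P(V_0^*)$. By Sylvester's theorem $x\mapsto(a(x))_a$ is an embedding of $\mathbb P^1$, and we have just seen that its image does not depend on $t$. After a M\"obius transformation depending on $t$, the embedding itself does not depend on $t$. Then $u_a$ is a function of $x$ alone, and so is $a^2/f$. The roots of $f$ are therefore constant, which contradicts $\xi\neq0$.
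\end{proof}

\begin{proposition}\label{dimtwo}
Let $S$ be a hyperelliptic special subvariety with $\dim S\geq2$. Then $g=3$ and $\dim S=2$. Moreover, an imaginary quadratic field $\Q(\sqrt{-d})$ acts on the abelian varieties of $S$, and $I=\sqrt{-d}/\sqrt d$ is symplectic. Its eigenspaces $V_+,V_-\subset V$ for $i,-i$ have dimensions $2,1$, and $T$ is the space of forms that vanish on $V_+\times V_+$ and on $V_-\times V_-$.
\end{proposition}

\begin{proof}
We work at a point of $S\cap\Hg_g$. By Lemma~\ref{rank} every non-zero $\xi\in T$ has rank at least $g-1$. The space $T$ contains all the matrices $(\xi\bar\xi)^k\xi$, hence also the parts of $\xi$ belonging to its different singular values. Since $2(g-1)>g$, there is only one non-zero singular value. So the rank equals $\tr(\xi\bar\xi)^2/\tr((\xi\bar\xi)^2)$, and by continuity it is constant on $T\setminus\{0\}$. It is $g-1$, because $\det$ has a non-trivial zero on $T$. Thus
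$$\xi\bar\xi\xi=|\xi|^2\xi,\qquad\text{where }|\xi|^2=\tr(\xi\bar\xi)/(g-1).$$

Take orthonormal $\xi,\eta\in T$ and apply this to $\xi+z\eta$. The coefficients of $\bar z$, $z$ and $z^2$ give
$$\xi\bar\eta\xi=0,\qquad\eta\bar\xi\xi+\xi\bar\xi\eta=\eta,\qquad\eta\bar\xi\eta=0.$$
In a basis in which $\xi=\operatorname{diag}(1,\dots,1,0)$, this says that $\eta=\left(\begin{smallmatrix}0&c\\c^t&0\end{smallmatrix}\right)$ with $c\in\C^{g-1}$ and $c^tc=0$. So $\eta$ has rank $2$ and $g=3$. An isotropic subspace of $\C^2$ has dimension at most one, so $\dim T=2$. The upper block of $\xi$ is $c\bar c^t+\bar cc^t$. Hence $T$ consists of the symmetric products of $(c,0)$ with the vectors orthogonal to it.

This is the stated shape, for an orthogonal decomposition $V=V_+\oplus V_-$, which we use to define $I$. The space $T$ generates $\mathfrak{su}(2,1)$, whose commutant in $\operatorname{End}(H)$ is $\R[I]\simeq\C$. So $G^{\rm der}_\R$ has no compact factor, and the commutant of $G^{\rm der}$ over $\Q$ is an imaginary quadratic field.
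\end{proof}

\begin{proposition}\label{dimone}
Let $S$ be a hyperelliptic special curve containing a simple CM point. Then $H_0=0$ in \eqref{eq:dec}, and $S$ is compact. Moreover $\operatorname{Lie}G^{\rm der}_\C=\mathfrak{sl}_2^d$ with $d\geq3$, the Galois group of $\Q$ permutes the factors transitively, and $H_\C$ is the tensor product of their standard representations. In particular $g=2^{d-1}\geq4$.
\end{proposition}

\begin{proof}
There is only one non-compact factor, so $G^{\rm der}$ is $\Q$-simple with complex Lie algebra $\mathfrak{sl}_2^d$. By Lemma~\ref{rank}, $\dim H_0\leq2$, so the compact factors act trivially on $H_0$. Then $H_0$ is the space of invariants of $G^{\rm der}$, which is a rational Hodge substructure. It is zero because some point of $S$ is simple.

By Galois conjugation every factor acts on $H_\C$ as a sum of standard representations. So $H_\C$ is a multiple of their tensor product. The Hodge circle lies in $\SL(\LL)$, so the commutant of $G^{\rm der}$ is contained in the endomorphism algebra of every point. At the simple CM point this algebra is a field, so the multiplicity is one. Hence $2g=2^d$ and $d\geq3$. A $\Q$-simple group with a compact real factor is anisotropic, so $S$ is compact.
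\end{proof}

\section{Picard surfaces of genus $3$ hyperelliptic curves}\label{Sec:genus3}

Grushevsky and M\"oller \cite{GM} showed that there are infinitely many hyperelliptic special curves in $\Ag_3$. In higher dimension there is a single example.

\begin{theorem}\label{surface}
For $g\geq3$, the only hyperelliptic special subvariety of dimension at least $2$ is the closure in $\Ag_3$ of the family \eqref{eq:Weng}.
\end{theorem}

\begin{proof}
The family \eqref{eq:Weng} has two moduli, and $(x,y)\mapsto(-x,iy)$ acts on $V$ with signature $(2,1)$. So its closure is a Picard modular surface. Conversely, let $S$ be as in Proposition~\ref{dimtwo}, with symmetric domain $\mathbb B\subset\mathbb H_3$. It is enough to show that $I$ preserves the period lattice. Indeed, by Torelli's theorem the curves of $S$ then have an automorphism whose square is the hyperelliptic involution, so they are of the form \eqref{eq:Weng}.

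\emph{Step 1: a curve of products.} Some even theta constant $\vartheta[m]$ vanishes on $\mathbb B$. Let $Q\in\operatorname{Sym}^2V$ be the quadratic term of $\vartheta[m](z,\tau)$. By the heat equation $Q$ is annihilated by $T$, so $Q=Q_++Q_-$ with $Q_\pm\in\operatorname{Sym}^2V_\pm$. At a hyperelliptic Jacobian $Q$ is the equation of the canonical conic and has rank $3$.

On $\mathbb B$ we have $\det V_+\simeq V_-$ as $\operatorname{SU}(2,1)$-bundles. So $\disc Q_+$ is a non-zero modular form with values in $(\det V)^2$, for a congruence subgroup. It has a zero, since otherwise its inverse would be a modular form of negative weight, by Koecher's principle.

At the zeros $Q$ has rank at most $2$, so the p.p.a.v.\ is decomposable. There are countably many decompositions of the lattice. Hence, over some small disc $\Delta$ in the zero set, the p.p.a.v.\ is a product $E_0\times B$ with $\dim E_0=1$. We may assume that $m$ is odd on both factors. Otherwise an even theta constant of $B$ vanishes, so $B$ is a product of two elliptic curves on which $m$ is odd, and we take one of those as $E_0$.

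Now $Q=vw$, where the non-zero differentials $v$ on $E_0$ and $w$ on $B$ are the gradients of the odd theta functions. As $Q$ has rank $2$ and $Q_+$ has rank at most $1$, after scaling we have $v=v_++v_-$ and $w=v_+-v_-$ with $0\neq v_\pm\in V_\pm$. So $Iv=iw$.

The curve $E_0$ varies over $\Delta$. Otherwise $v$ would lie in the kernel of a tangent vector $\xi\neq0$ of $\Delta$. Then so would $Iv$ and $v_-$, which forces $\xi=0$.

\emph{Step 2: $B$ is a product.} The differential $w$ comes from the elliptic curve $\sqrt{-d}\,E_0\subset B$. The complement of this curve in $B$ is stable under $\sqrt{-d}$, so it is constant over $\Delta$.

Suppose that $B$ is generically a Jacobian. Then $w$ has a double zero, being the gradient of an odd theta function. Its periods form a lattice, so $\Delta$ is an arc of a Teichm\"uller curve in the stratum of genus $2$ differentials with a double zero. The second Lyapunov exponent of such a curve is $1/3$ by \cite{Bainbridge}, whereas a constant factor makes it $0$; see also \cite{Moller}. This is a contradiction.

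So over $\Delta$ we have a product of curves $E_j=\C/\Lambda_j$ for $j=0,1,2$, with $dz_0=v$ and $dz_1=w$. The characteristic is odd on $E_0$ and $E_1$ and even on $E_2$. Since $dz_2$ is orthogonal to $v_-$, it lies in $V_+$. Therefore
$$I(z_0,z_1,z_2)=(iz_1,iz_0,iz_2),\qquad(\partial_0-\partial_1)\partial_2\in T.$$

\emph{Step 3: the lattices.} Let $s_2(\Lambda)$ be the lattice function of weight $2$ with
$$s_2(\Z+\tau\Z)=\frac{\pi^2}3\left(1-24e^{2\pi i\tau}-\cdots\right)-\frac\pi{\operatorname{Im}\tau},$$
that is, the non-holomorphic Eisenstein series. Up to a constant we have $\Theta=\Theta_0(z_0)\Theta_1(z_1)\Theta_2(z_2)$. For $j=0,1$, the factors are given by the Weierstrass functions of $\Lambda_j$:
$$\Theta_j=e^{-s_2z^2/2}\sigma(z)=z-\frac{s_2}2z^3+\left(\frac{s_2^2}8-\frac{g_2}{240}\right)z^5+\cdots.$$
The last factor is even, with $\Theta_2(0)=1$ and $(\log\Theta_2)''=-\wp(z+\omega)-s_2(\Lambda_2)$ for a half-period $\omega$ of $\Lambda_2$. Lemma~\ref{heat} gives
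$$(\partial_0-\partial_1)^k(\Theta_0\Theta_1)(0)\cdot\Theta_2^{(k)}(0)=0\qquad\text{for all }k.$$
For $k=2$ we get $\Theta_2''(0)=0$. Then $\Theta_2^{(4)}(0)=-\wp''(\omega)\neq0$ and $\Theta_2^{(6)}(0)=-12\wp(\omega)\wp''(\omega)$. For $k=4$ we get $s_2(\Lambda_0)+s_2(\Lambda_1)=0$, that is, $s_2(i\Lambda_1)=s_2(\Lambda_0)$.

Scale so that $\Lambda_0=\Z+\tau\Z$, where $\tau$ ranges over an open set. Since $I$ is a constant symplectic map, proportional to a rational one, $i\Lambda_1=a^{-1}\Z+(a\tau+b)\Z$ for real constants $a>0$ and $b$. So
$$a^2s_2\left(\Z+(a^2\tau+ab)\Z\right)=s_2(\Z+\tau\Z)$$
identically in $\tau$. The first two Fourier coefficients give $a=1$ and $b\in\Z$. Hence $i\Lambda_1=\Lambda_0$.

For $k=6$ the first factor is now $6g_2(\Lambda_0)$, which is not identically zero. So $\wp(\omega)=0$, whence $g_3(\Lambda_2)=0$ and $i\Lambda_2=\Lambda_2$. Thus $I$ preserves $\Lambda_0\oplus\Lambda_1\oplus\Lambda_2$.
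\end{proof}

\section{Singular fibers over a Shimura curve}\label{Sec:Fibers}

Let $S$ be as in Proposition~\ref{dimone}. A neat level structure of even level gives a compact Riemann surface $Y$ over $S$, uniformized by the disc. It carries a stable family $p:X\to Y$ of compact type whose Weierstrass points are sections. Let $Y^\circ$ be the locus of smooth fibers. Since $\Hg_g$ is affine, $Y^\circ\neq Y$.

At each point $V\simeq U\otimes\C$. The Hodge metric is the Hermitian extension of the Euclidean product of $U$, and a suitably scaled tangent vector $\xi$ is its bilinear extension. In particular $\xi$ is a unitary matrix.

A node splits $V$ into two orthogonal summands. By the plumbing formula \cite{Yamada}, the mixed block of $\xi$ is proportional to the derivative of the smoothing parameter times the product of the evaluations at the two branches. So it has rank at most one. It is not zero, since otherwise the whole line $t\xi$ would consist of products. Hence $X$ is smooth, and all components of all fibers have positive genus.

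The bound $g\leq4$ in the next proposition is a case of \cite[Theorem 4.1]{Chen}. That proof also combines the mixed blocks with cup products of the class of the Abel map, and the use of such classes for this problem goes back to Hain \cite{Hain}. We need the case of equality, so we give a direct proof.

\begin{proposition}\label{tails}
We have $g=4$. Every singular fiber is the union of a smooth curve $C$ of genus $3$ and an elliptic curve $E$, and $\xi(\omega_0,\omega_0)=0$ for the differential $\omega_0$ of $E$.
\end{proposition}

\begin{proof}
Regard $H=R^1p_*\R$ as a local system. The hyperelliptic involution $\iota$ acts by $-1$ on $R^1p_*$ and trivially on $R^0p_*$ and $R^2p_*$. So there is a unique anti-invariant class $\varepsilon\in H^1(X,p^*H^*)$ that restricts to the identity of $H$ on the fibers.

Fix a Weierstrass section $W$ and put $\psi=-W^2$. For a node $\gamma$, let $\Gamma_\gamma$ be the side of the fiber that does not meet $W$, and let $h_\gamma$ be its genus. Let $\omega_\gamma\in\Lambda^2H^*$ be the intersection form of $\Gamma_\gamma$, and let $\omega$ be that of the whole fiber. We claim that
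\begin{equation}\label{eq:cup}
\varepsilon\cup\varepsilon=\omega\,\big([W]+\psi[\text{fiber}]\big)-\sum_\gamma\omega_\gamma[\Gamma_\gamma]\quad\text{in }H^2(X,p^*\Lambda^2H^*).
\end{equation}
Both sides are $\iota$-invariant and have the same degree on every component of every fiber. By the Leray spectral sequence their difference comes from $Y$. Both sides restrict to zero on $W$, the left one because $\iota$ fixes $W$ pointwise. This proves \eqref{eq:cup}.

The divisors $\Gamma_\gamma$ are mutually orthogonal and have square $-1$. So the square of \eqref{eq:cup} is the class of $\psi\,\omega\otimes\omega-\sum\omega_\gamma\otimes\omega_\gamma$ in the monodromy coinvariants of $(H^*)^{\otimes4}$. On the other hand $\varepsilon^4$ is alternating. Hence
\begin{equation}\label{eq:phi}
\psi\,\phi(\omega\otimes\omega)=\sum_\gamma\phi(\omega_\gamma\otimes\omega_\gamma)
\end{equation}
for every $\SL(\LL)\times\operatorname O(U)$-invariant functional $\phi$ that kills the alternating forms. We use two such functionals:
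$$\phi_1(F)=\tfrac12F_{abcd}\left(\omega^{ab}\omega^{cd}+\omega^{ac}\omega^{bd}\right),\qquad\phi_2(F)=\mathbf E\,F(l\otimes u,\,l'\otimes u,\,l\otimes u,\,l'\otimes u).$$
Here $l,l'$ is a symplectic basis of $\LL$, and $\mathbf E$ is the mean over a standard Gaussian vector $u\in U$.

Write $h=h_\gamma$. Then $\phi_1(\omega_\gamma\otimes\omega_\gamma)=2h^2+h$. Let $P$ be the orthogonal projector of $V$ onto the differentials of $\Gamma_\gamma$. We have $\omega_\gamma(l\otimes u,l'\otimes u)=u^t(\operatorname{Re}P)u$, so
$$\phi_2(\omega_\gamma\otimes\omega_\gamma)=(\tr P)^2+2\tr\left((\operatorname{Re}P)^2\right)=h^2+h+\tr(P\bar P).$$
The last term is the squared Hilbert--Schmidt norm of the diagonal block of $\xi$ on $\Gamma_\gamma$. As $\xi$ is unitary, it equals $h-\mu_\gamma^2$, where $\mu_\gamma\leq1$ is the norm of the mixed block, which has rank one. The values of $\phi_1$ and $\phi_2$ at $\omega\otimes\omega$ are $g(2g+1)$ and $g(g+2)$. Eliminating $\psi$ from \eqref{eq:phi} we find
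$$\sum_\gamma\Big(3h_\gamma(g-h_\gamma)-(2g+1)+(2g+1)(1-\mu_\gamma^2)\Big)=0.$$
Each term is at least $g-4\geq0$. So $g=4$, every node cuts off an elliptic tail, and $\mu_\gamma=1$. The last equality says that $\xi$ is zero on the tail.

Suppose that a fiber has two tails. They are not adjacent, so their differentials span a plane $U'\subset U_\C$ that is isotropic for $\xi$. We have $d=3$ and $U_\C=\C^2\otimes\C^2$. After exchanging the two factors if necessary, $U'=e\otimes\C^2$ for a vector $e$, and the complementary isotropic plane $\bar U'$ is of the same form. The cohomology of the two tails is $(\LL^{1,0}\otimes U')\oplus(\LL^{0,1}\otimes\bar U')$. It is stable under the third factor $\mathfrak{sl}_2$ but not under the first. This is impossible for a rational subspace, since the factors are Galois conjugate.
\end{proof}

\section{Mumford families of genus $4$ hyperelliptic curves}\label{Sec:genus4}

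We keep the notation $Y$ and $Y^\circ$ of Section~\ref{Sec:Fibers}. This section proves the following result.

\begin{theorem}\label{curve}
For $g\geq3$ there is exactly one hyperelliptic special curve containing a simple CM point, namely the closure in $\Ag_4$ of the family \eqref{eq:BHPS}. Each of its singular fibers consists of the curves $y^2=x^7-1$ and $y^2=x^3-35x+98$, joined at infinity.
\end{theorem}

Below, a subscript on a polynomial in $x$ denotes a coefficient, as in $f=\sum f_kx^k$.

\subsection{A model at a singular fiber}
Fix a singular fiber $C\cup E$, and let $t$ be a disc coordinate centered at it. Since $\xi$ is unitary and $\xi(\omega_0,\omega_0)=0$, there is a differential $\omega_1$ on $C$ such that $\xi:V\to\bar V$ sends $\omega_0$ into $\C\bar\omega_1$ and $\omega_1$ into $\C\bar\omega_0$. Let $\omega_2,\omega_3$ span the orthogonal complement of $\omega_0,\omega_1$. By the formula for the mixed block, $\omega_2$ and $\omega_3$ vanish at the node and $\omega_1$ does not.

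We extend these to the holomorphic differentials of classes $\omega_j+t\xi\omega_j$. In this frame the derivative of the period map is a constant matrix. Moreover,
\begin{equation}\label{eq:const}
\omega_1\text{ and }\omega_0/t\text{ have constant periods on the cycles of }C.
\end{equation}

The node has thickness $2$ on $X/\iota$. So there is a model $y^2=f(x,t)$ in which $f(x,0)$ is separable of degree $7$, and the other three roots satisfy $1/e=O(t^2)$, with differences $1/e-1/e'$ of order exactly $t^2$. In particular $f_{7+j}=O(t^{2j})$. The polynomials $1,x,x^2,tx^3$ give a frame of the Hodge bundle, and the last one specializes to the differential of $E$. We write
$$\omega_1=\alpha\,dx/y,\qquad\omega_0=t\beta\,dx/y.$$
The cubics $\alpha,\beta$ are holomorphic in $t$, the coefficients $\alpha_2$ and $\beta_3$ are units, and $\alpha_3=O(t^2)$. In $\omega_2$ and $\omega_3$ the coefficients of $x^2$ and $x^3$ are $O(t)$ and $O(t^2)$.

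From now on $\xi$ is the derivative of the period map at $t$, normalized by \eqref{eq:Rauch}. Let $R(x,z)=\sum R_{jk}x^jz^k\in\operatorname{Sym}^2S_3$ be the inverse form, and put $q(x)=R(x,x)$. Then $R$ is a constant multiple of $\omega_0\omega_1$ plus a constant quadratic form in $\omega_2,\omega_3$. So $R$ is holomorphic at $t=0$, the coefficient $R_{23}$ has a simple zero, $R_{22}=O(t)$ and $R_{33}=O(t^3)$. It follows that the binary sextic $q$ has a root, holomorphic in $t$, with $1/x=O(t^2)$. We move this root to $\infty$. This keeps all the above properties and makes $R_{33}=0$.

\begin{lemma}\label{shape}
There are a monic quadratic $\Pi$, a polynomial $n\in S_1$ prime to $\Pi$, and scalars $w,b$, all holomorphic at $t=0$, such that $w$ has a simple zero and
\begin{align*}
R&=w(x+z+2b)\Pi(x)\Pi(z)+\frac{\Pi(x)n(z)-n(x)\Pi(z)}{x-z},\\
q&=2w(x+b)\Pi^2+\Pi'n-\Pi n'.
\end{align*}
If $m\in S_1$ is the inverse of $n$ modulo $\Pi$, then for $a\in S_6$
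\begin{equation}\label{eq:xi}
\xi(a)=\sum_{\Pi=0}\Res\frac{am\,dx}\Pi-\Res_\infty\frac{a\,dx}{w(x+b)^2\Pi^2}.
\end{equation}
\end{lemma}

\begin{proof}
Near $t=0$ the form $\xi$ is holomorphic on $S_2$ and non-degenerate on $S_1$. Let $\Pi$ be the monic quadratic orthogonal to $S_1$. Since $R_{33}=0$, the form is degenerate on $S_2$, so $\xi(\Pi S_2)=0$. On $S_4$ the functional $\xi$ is then the first term of \eqref{eq:xi}, for some $m$ invertible modulo $\Pi$. Define $w$ and $b$ by $\xi(x\Pi^2)=1/w$ and $\xi(x^2\Pi^2)=-2b/w$. This gives \eqref{eq:xi}. We obtain $R$ by inverting $\xi$ in the basis $1,x,\Pi,(x+b)\Pi$. Finally $R_{23}=w$ and $R_{22}=2w(b+\Pi_1)$, which gives the claims about $w$ and $b$.
\end{proof}

\subsection{Absolute invariants}
As a representation of $\SL_2$ we have $\operatorname{Sym}^2S_3=S_6\oplus S_2$. The components of $R$ are $q$ and
$$q^*=(3R_{02}-R_{11})+(9R_{03}-R_{12})x+(3R_{13}-R_{22})x^2.$$
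If we translate $x$ so that $\Pi=x^2-\delta$, then Lemma~\ref{shape} gives
\begin{equation}\label{eq:qstar}
q^*=-(n_1+6wb\delta)-8w\delta x-2wbx^2,\qquad\det R=w^2(n_0^2-\delta n_1^2).
\end{equation}
In the same coordinate put
$$A=w(n_0+2wb^2\delta),\qquad B=w(bn_1+6wb^2\delta-8w\delta^2).$$
These are invariants of $R$ of degree $2$, because $\disc q^*=-8B$ and
$$120q_0q_6-20q_1q_5+8q_2q_4-3q_3^2=16(B-5A).$$

\begin{lemma}\label{constants}
The functions $A^2/\det R$ and $AB/\det R$ are constant on $Y^\circ$. So is, for each root $e$ of $f$, the function
$$\Psi_e=\left(\frac{q(e)^4}{f'(e)^3}\right)^6\frac{\disc f}{(\det R)^6},$$
where $\disc f$ is the discriminant of the binary form of degree $10$.
\end{lemma}

\begin{proof}
These expressions are $\SL_2$-invariant; for $\Psi_e$, note that $q(e)$ and $f'(e)$ have degrees $6$ and $8$ in homogeneous coordinates of $e$. They have degree zero in $f$ and in $R$. So they depend neither on the model nor on the local parameter, and they are holomorphic functions on $Y^\circ$. Since $Y$ is compact, it is enough to bound them near each singular fiber.

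For the first two this is clear from the formulas. Next, $\disc f$ and $(\det R)^6$ both have order $12$ in $t$. This bounds $\Psi_e$ for the seven bounded roots. For the other three we use the coordinate $1/x$. In it the sextic is $2R_{23}/x+O(1/x^2)$, so its value at such a root is $O(t^3)$, while the derivative of the form $f$ has order exactly $t^4$.
\end{proof}

Differentiating $\Psi_e$, we find a function $c(t)$, holomorphic at $0$ and independent of $e$, such that
\begin{equation}\label{eq:roots}
4\,\frac{d}{dt}q(e)=q(e)\left(3\,\frac d{dt}\log f'(e)+c\right).
\end{equation}
This is also true if $\Psi_e=0$, since then $q(e)=0$ identically.

\subsection{The differential equations}
Define $r,s\in S_1$ and polynomials $L,M$ by
\begin{equation}\label{eq:LM}
f=rn+\Pi L,\qquad f'=sn+\Pi M.
\end{equation}
Let $[\;\cdot\;]_+$ denote the polynomial part at $\infty$. Then
\begin{equation}\label{eq:f}
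\dot f+vf'=2\lambda f,
\end{equation}
where, for suitable functions $\gamma_j(t)$,
\begin{align*}
v&=-\frac{2r}\Pi+2\left[\frac f{w(x+b)^2\Pi^2}\right]_++\gamma_0+\gamma_1x+\gamma_2x^2,\\
\lambda&=-\frac s\Pi+\left[\frac{f'}{w(x+b)^2\Pi^2}\right]_++\gamma_3+5\gamma_2x.
\end{align*}
Indeed, $2\lambda f-vf'$ lies in $S_{10}$ and moves a root $e$ with speed $v(e)$. By the residue theorem, \eqref{eq:Rauch} then becomes \eqref{eq:xi}. This computation holds when $f$ has no root at $\Pi=0$ or $\infty$, and hence always, by continuity in $f$. The $\gamma_j$ account for the kernel described in Section~\ref{SubSec:Rauch}.

Let $v_j,\lambda_j$ for $j\geq0$ be the coefficients of the polynomial parts of $v,\lambda$. Put $\kappa=f_8/w=O(t)$. The formulas show that $v_3,v_4,\lambda_2,\lambda_3$ are $O(t^3)$, and that $5v_2-\lambda_1=2\kappa+O(t^3)$. The polynomials $f,f',xf',x^2f'-10xf$ remain independent at $t=0$, so $v_0,v_1,v_2,\lambda_0$ are holomorphic there. By an affine change of $x$ and a scaling of $y$, both holomorphic in $t$, we arrange that
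$$v_0=v_1=\lambda_0=0,\qquad f_7(0)=1,\qquad\Pi(x,0)=x^2-\delta.$$

\begin{lemma}\label{ODE}
Put $N=3\Pi'^2-4\Pi\Pi''$. Then
\begin{equation}\label{eq:q}
4\dot q+4vq'+3v'q-6\lambda q-cq=2fN/\Pi^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi=4vq'+3v'q-6\lambda q-2fN/\Pi^2$. Using Lemma~\ref{shape} and \eqref{eq:LM} we get
$$\Pi^2\Phi\equiv6\Pi\Pi'\left(sn-(rn)'-\Pi'L\right)\equiv0\pmod{\Pi^2}.$$
So $\Phi$ is a polynomial, of degree at most $8$. At a root $e$ of $f$ with $\Pi(e)\neq0$, equation \eqref{eq:f} gives $\dot e=v(e)$ and $\frac d{dt}\log f'(e)=2\lambda(e)-v'(e)$. Hence
$$\Phi(e)=4\dot e\,q'(e)-3q(e)\frac d{dt}\log f'(e).$$
By continuity in $f$ this holds at every finite root. By \eqref{eq:roots} the polynomial $4\dot q+\Phi-cq$ has at least nine roots, so it is zero.
\end{proof}

The coefficient of $x^6$ in \eqref{eq:q} is $2w(26v_2-6\lambda_1)=8f_8+O(t^4)$. Therefore
\begin{equation}\label{eq:vl}
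v=-2r/\Pi+2\kappa x^2+O(t^3),\qquad\lambda=-s/\Pi+8\kappa x+O(t^3).
\end{equation}
The coefficients of $x^7$ and $x^8$ in \eqref{eq:f}, and of $x^5$ in \eqref{eq:q}, give
\begin{equation}\label{eq:top}
f_7=1+O(t^2),\qquad\dot f_8=2\kappa f_7+O(t^3),\qquad4\dot w-cw=4+O(t^2).
\end{equation}
Define the constant $\sigma$ by $f_8=-3\sigma t^2+O(t^3)$. We now use \eqref{eq:const}.

\begin{lemma}\label{flat}
We have $w=t+O(t^3)$. At $t=0$ we have $c=\dot b=0$ and
$$r=\sigma n,\qquad\dot\Pi=2r'-s,\qquad\dot r\equiv\sigma(2\dot n+2L'-M)\pmod\Pi.$$
\end{lemma}

\begin{proof}
Scale $\beta$ so that $\beta_3(0)=1$, and let $a$ be $\alpha$ or $\beta$. Let $a^\sharp\in S_1$ be the quotient of $a$ by $\Pi$, and let $a^\flat\in S_1$ be the remainder of $ma$. Put
$$D(a)=\dot a+(va)'-\lambda a+2f\cdot(a^\flat/\Pi)'+f'a^\flat/\Pi.$$
This is a polynomial, since $ra\equiv fa^\flat$ and $sa\equiv f'a^\flat$ modulo $\Pi$. By \eqref{eq:f},
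$$D(a)\,\frac{dx}y=\partial_t\Big(\frac ay\Big)dx+d\Big(\frac{va}y+\frac{2a^\flat y}\Pi\Big).$$
So, by \eqref{eq:const}, this differential has zero periods on the cycles of $C$.

The coefficients of $x^j$ in $D(a)$ with $j\geq6$ are $O(t^2a^\flat)+O(t^3)$. The classes of $x^jdx/y$ with $j\leq5$ form a basis of $H^1(C)$, so the same bound holds for all the coefficients. Up to this error, the coefficient of $x^5$ is $5a^\flat_1$. That of $x^4$ is $3a^\flat_0+2\kappa a_3$ plus a multiple of $a_1^\flat$. Hence
$$a^\flat=-\tfrac23\kappa a_3+O(t^3),\qquad D(a)=O(t^3).$$
In particular $a=a^\sharp\Pi+a^\flat n+O(t^3)$. Put $\Omega=\dot\Pi-2r'+s+2\kappa x^2\Pi'$. Substituting \eqref{eq:vl} in $D(a)$ gives, modulo $t^2$,
\begin{equation}\label{eq:D}
\begin{split}
0={}&\Pi\left(\dot a^\sharp+2\kappa(x^2a^\sharp)'-8\kappa xa^\sharp\right)+a^\sharp\Omega-2a_3r\\
&+\partial_t(a^\flat n)+a^\flat(2L'-M).
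\end{split}
\end{equation}

Take $a=\alpha$. Then $a_3=O(t^2)$, $a^\flat=O(t^3)$, and $a^\sharp$ is a non-zero scalar modulo $t^2$. So $\Omega\equiv0$ modulo $(\Pi,t^2)$. At $t=0$ we have $\deg\Omega\leq1$, and therefore $\Omega=0$ and $\dot\alpha^\sharp=0$. This gives $\dot\Pi$. For $a=\beta$ and $t=0$, the quotient of \eqref{eq:D} by $\Pi$ gives $\dot\beta^\sharp=0$.

Now $t\,\xi(\alpha\beta)$ is a non-zero constant and $\xi(\beta^2)=0$. By \eqref{eq:xi},
$$\xi(\alpha\beta)=\frac{\alpha^\sharp_0\beta^\sharp_1+O(t^2)}w,\qquad\xi(\beta^2)=\frac{2\beta^\sharp_1(\beta^\sharp_0-b\beta_1^\sharp)}w+O(t^2).$$
So $w/t$ and $b$ are constant modulo $t^2$. Then \eqref{eq:top} gives $w=t+O(t^3)$, $c(0)=0$ and $f_8=-3\sigma t^2+O(t^4)$. Hence $\beta^\flat=2\sigma t+O(t^3)$. Finally, \eqref{eq:D} for $a=\beta$ reads
$$r\equiv\sigma n+\sigma t(\dot n+2L'-M)\quad\text{modulo }(\Pi,t^2),$$
which gives $r$ and $\dot r$ at $t=0$.
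\end{proof}

\subsection{The component of genus $3$}

\begin{proposition}\label{genus3part}
At $t=0$ we have $n_1=\delta=0$, $\sigma\neq0$ and $f=x^7+bx^6+\sigma n_0^2$.
\end{proposition}

\begin{proof}
All quantities in this proof are evaluated at $t=0$. We have
\begin{equation}\label{eq:fdot}
\dot f=2(rf'-sf)/\Pi=2(rM-sL),\qquad N=4x^2+8\delta.
\end{equation}

\emph{The derivative of \eqref{eq:q}.} We differentiate \eqref{eq:q} in $t$, expand at $\infty$ and drop the terms that are $O(x^2)$. By Lemma~\ref{flat} and \eqref{eq:vl}, the left side is
$$32(x+b)\Pi\dot\Pi+(4v\partial_x+3v'-6\lambda)\big(2(x+b)\Pi^2\big)+60\sigma n_1x^3.$$
On the right side we use $N/\Pi^2=4(x+a)^{-2}+16\delta(x+a)^{-4}+\cdots$ for $\Pi=(x+a)^2-\delta$. The coefficient of $x^4$ gives $-32s_1+12s_1=-16s_1+8s_1$, so $s_1=0$. Thus $s$ and $\dot\Pi$ are scalars, and $\dot\delta=s-2r_1$ with $r_1=\sigma n_1$. The coefficient of $x^3$ gives
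$$32(2r_1-s)+(12s-68r_1)+60r_1=8(14r_1-2s)+32(s-2r_1).$$
Hence
\begin{equation}\label{eq:s}
s=\tfrac29\sigma n_1,\qquad\dot\delta=-\tfrac{16}9\sigma n_1.
\end{equation}
If $\sigma=0$, then $r=s=0$, and $\Pi$ divides both $f$ and $f'$. So $\sigma\neq0$.

Write $L=\Pi F+l_1x+l_0$, with $F$ a monic cubic, and put $\theta=-\frac89\sigma n_1$. Comparing the derivative of $f=\sigma n^2+\Pi L$ with \eqref{eq:LM} gives $xL\equiv\theta n$ modulo $\Pi$. More precisely,
\begin{equation}\label{eq:l}
l_0=\theta n_1,\qquad\delta l_1=\theta n_0,\qquad M=L'+2xF+2l_1.
\end{equation}

\emph{The equation \eqref{eq:q} itself.} Its polynomial part at $\infty$ is
\begin{multline*}
8(x+b)\Pi^2+4\big(\dot n_1x^2+2\dot n_0x+\delta\dot n_1+\dot\delta n_1\big)+n_1(6s-10r_1)\\
=(8x^2+16\delta)F+8l_1x+8(\sigma n_1^2+l_0).
\end{multline*}
The coefficients of $x^4,x^3,x^2,x$ give
\begin{equation}\label{eq:ndot}
F_2=b,\qquad F_1=-4\delta,\qquad\dot n_1=2F_0+8b\delta,\qquad\dot n_0=l_1-9\delta^2,
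\end{equation}
and the constant term gives
\begin{equation}\label{eq:one}
5b\delta^2-\delta F_0=\tfrac{25}{12}\sigma n_1^2.
\end{equation}

\emph{The derivative of \eqref{eq:LM}.} Modulo $\Pi$ we have $\dot f\equiv\dot rn+r\dot n+\dot\Pi L$, and $2L'-3M\equiv-8xF-7l_1$ by \eqref{eq:l}. Inserting \eqref{eq:fdot}, \eqref{eq:s} and Lemma~\ref{flat}, we get
\begin{equation}\label{eq:cong}
n\,(3\dot n-8xF-7l_1)\equiv-\tfrac{20}9n_1L\pmod\Pi.
\end{equation}
Here $xF\equiv(b\delta+F_0)x-3\delta^2$.

Suppose first that $n_1=0$. By \eqref{eq:ndot} the constant term of \eqref{eq:cong} gives $l_1=-\frac34\delta^2$. As $\delta l_1=0$, we get $\delta=l_1=0$. The coefficient of $x$ then gives $F_0=0$. So $f=x^7+bx^6+\sigma n_0^2$, as claimed.

Suppose now that $n_1\neq0$. Since $n$ is prime to $\Pi$, \eqref{eq:l} shows that $\delta\neq0$. So $L\equiv\theta xn/\delta$, and we can divide \eqref{eq:cong} by $n$. Its two coefficients give
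\begin{equation}\label{eq:two}
l_1=-\tfrac34\delta^2,\qquad8b\delta^2-\delta F_0=\tfrac{80}{81}\sigma n_1^2.
\end{equation}
In particular $n_0\neq0$. Scale $x$, $y$ and $t$ by constants so that $\delta=n_0=1$, and write $\nu=n_1$. Then \eqref{eq:s}--\eqref{eq:two} give
$$\sigma\nu=\tfrac{27}{32},\quad b=-\tfrac{355}{1152}\nu,\quad\dot n_1=-\tfrac{145}{16}\nu,\quad\dot n_0=-\tfrac{39}4,\quad\dot\delta=-\tfrac32.$$

By Lemma~\ref{constants}, the functions $\det R/A^2$ and $B/A$ have derivative zero. The translation that centers $\Pi$ is $O(t^2)$, so it does not affect these derivatives. We obtain
\begin{align*}
2\dot n_0-\dot\delta\nu^2-2\nu\dot n_1&=2(1-\nu^2)(\dot n_0+2b^2),\\
b\dot n_1+6b^2-8&=b\nu(\dot n_0+2b^2).
\end{align*}
The first equation is $\nu^2=32b^2(1-\nu^2)$, that is, $1-\nu^2=\frac1{32}\left(\frac{1152}{355}\right)^2$. So $|\nu|<1$ and $|b|<\frac13$. The second equation is $8=\frac{11}{16}b\nu+6b^2-2b^3\nu$, and its right side has absolute value less than $1$. This is a contradiction.
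\end{proof}

\begin{cor}\label{octa}
The covariant $q^*$ vanishes identically.
\end{cor}

\begin{proof}
By Lemma~\ref{shape} and Proposition~\ref{genus3part}, at every singular fiber
$$\lim_{t\to0}t^{1/4}R(t^{-1/4}x,t^{-1/4}z)=R_\infty:=(x+z)(x^2z^2+n_0(0)).$$
So for every invariant $J$ of $R$, of degree $k$, the holomorphic function $J^4/(\det R)^k$ on $Y^\circ$ is bounded. It is therefore constant, and a multiple of $R$ has the same invariants as $R_\infty$. The sextic of $R_\infty$ has distinct roots, so $R_\infty$ is a stable point and its invariants determine its orbit. The quadratic covariant of $R_\infty$ is zero, so the same holds for $R$.
\end{proof}

\subsection{The elliptic component}

\begin{proof}[Proof of Theorem~\ref{curve}]
By Corollary~\ref{octa} and \eqref{eq:qstar}, after a translation of $x$ we have $\Pi=x^2$, $b=0$ and $n=n_0$ for all $t$. So $q=2(wx^5+nx)$. The translation may change $v_0$, but by rescaling we keep $v_1=\lambda_0=0$. Constant scalings give $n(0)=1$ and $\sigma=-1$. Thus
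$$f(x,0)=x^7-1,\qquad f_8\sim3t^2,\qquad w\sim t.$$
Now $v$ and $\lambda$ are Laurent polynomials:
\begin{align*}
v&=-\tfrac2n\left(f_0x^{-2}+f_1x^{-1}\right)+v_0+v_2x^2+\tfrac2w\left(f_9x^3+f_{10}x^4\right),\\
\lambda&=-\tfrac1n\left(f_1x^{-2}+2f_2x^{-1}\right)+\left(5v_2-\tfrac2wf_8\right)x+\tfrac1w\left(9f_9x^2+10f_{10}x^3\right).
\end{align*}
For $k\neq1,5$, the coefficient of $x^k$ in \eqref{eq:q} is
$$w\big((3k+8)v_{k-4}-6\lambda_{k-5}\big)+n\big((3k+4)v_k-6\lambda_{k-1}\big)=4f_{k+2}.$$
The cases $k=0,6$ give $v_0=-2f_2/n$ and $v_2=2f_8/w$. The cases $k=3,4$ give
\begin{equation}\label{eq:lin}
f_5=-7\left(\tfrac wnf_1+\tfrac nwf_9\right),\qquad f_6=-7\left(\tfrac wnf_2+\tfrac nwf_{10}\right).
\end{equation}
Equation \eqref{eq:f} becomes
\begin{align*}
\dot f_k={}&\tfrac2n\big((k+3)f_0f_{k+3}+(k+1)f_1f_{k+2}+(k-1)f_2f_{k+1}\big)\\
&+\tfrac2w\big((9-k)f_8f_{k-1}+(11-k)f_9f_{k-2}+(13-k)f_{10}f_{k-3}\big).
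\end{align*}

We read off the leading terms one after another, recalling that $f_9=O(t^4)$ and $f_{10}=O(t^6)$. The case $k=4$ gives $f_4\sim-14t$. Then $\dot f_1\sim(112-48)t$, so $f_1\sim32t^2$. By \eqref{eq:lin} we have $f_5=O(t^3)$. The case $k=2$ now gives $f_2=O(t^4)$, and hence $f_6=O(t^5)$. Next,
$$\dot f_5=(-48+384-336)t^2+O(t^3)=O(t^3),$$
so \eqref{eq:lin} gives $f_9\sim-32t^4$. Then $\dot f_2\sim(-2688+1344+576)t^3$, so $f_2\sim-192t^4$. Finally
$$\dot f_6\sim(576+1344-1920+4480)t^4,$$
so $f_6\sim896t^5$, and \eqref{eq:lin} gives $f_{10}\sim64t^6$.

In the coordinate $u=t^2x$ the elliptic component is therefore
$$E:\ \eta^2=u(1+3u-32u^2+64u^3).$$
In the variable $1+1/u$ this is the curve in the statement. The differential $tx^3dx/y$ specializes to $\pm du/\eta$, and the sign is absorbed by an automorphism of $E$. Since $R=(x+z)(wx^2z^2+n)$, the form $\xi$ at $t=0$ pairs $1$ with $x$ and $x^2$ with $tx^3$, with value $1$, and its other entries are zero.

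We have determined a point of the special curve together with the tangent direction of a branch through it. By Section~\ref{SubSec:disc} this determines the curve. So there is at most one.

For existence we use the result of \cite{BHPS} quoted in the introduction: \eqref{eq:BHPS} gives a hyperelliptic special curve of Mumford type. It is attached to a quaternion algebra over a totally real cubic field $F$. Every CM quadratic extension $K/F$ that splits this algebra gives CM points. Their Hodge group is the norm one torus of $K/F$, acting on $H_\C$ with weights $\pm\epsilon_1\pm\epsilon_2\pm\epsilon_3$; see \cite{Noot}. By weak approximation there are infinitely many $K$ whose Galois group contains all the sign changes. For these the eight weights are conjugate, so the CM points are simple.
\end{proof}

\begin{example}
The proof of uniqueness does not use the equation \eqref{eq:BHPS}, so that equation checks our computations. At $t=1$ its right side is
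$$-\tfrac1{64}\,x(x+2)^7(44x^2-49x+14).$$
The component of genus one is branched at $-2$, $0$ and the roots of the quadratic factor. The map $x\mapsto41-96/(x+2)$ sends these points to $\infty$, $-7$ and $(7\pm\sqrt{-7})/2$. The last three are the roots of $x^3-35x+98$, as Theorem~\ref{curve} predicts.
\end{example}

\section{CM hyperelliptic curves}\label{Sec:CM}

\begin{proof}[Proof of Theorem~\ref{main}]
The Andr\'e--Oort theorem \cite{Tsimerman} says that the Zariski closure of any set of CM points of $\Ag_g$ is a finite union of special subvarieties. We apply it to the Jacobians of the CM hyperelliptic curves of genus $g$. A component of positive dimension is hyperelliptic and contains a simple CM point. By Theorems~\ref{surface} and~\ref{curve} it is the closure of \eqref{eq:Weng} or of \eqref{eq:BHPS}.

Every smooth curve in the first closure has an automorphism whose square is the hyperelliptic involution, so it is of the form \eqref{eq:Weng}. The second family misses only finitely many points of its closure. We saw in the proof of Theorem~\ref{curve} that \eqref{eq:BHPS} contains infinitely many CM curves. For \eqref{eq:Weng} this follows from the construction in the next proof.
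\end{proof}

\begin{cor}\label{fields}
For all but finitely many sextic CM fields $K$, the following hold:
\begin{enumerate}
\item[(i)] $K$ is the endomorphism algebra of the Jacobian of a genus $3$ hyperelliptic curve if and only if $i\in K$.
\item[(ii)] The genus $3$ CM curves with CM by the maximal order of $K$ are either all hyperelliptic or all non-hyperelliptic.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{main}, only finitely many fields without $i$ give a hyperelliptic curve. If $i$ is an endomorphism of the Jacobian of a CM curve, then $\pm i$ comes from an automorphism of the curve, by Torelli's theorem. Its square acts as $-1$, so the curve is hyperelliptic; this is Weng's remark. This proves (ii).

It remains to produce such a curve when $K=F(i)$, with $F$ a totally real cubic field. Choose $\gamma\in F$ with exactly one negative conjugate. The Hermitian form $\operatorname{Tr}_{K/\Q(i)}(\gamma x\bar y)$ has signature $(2,1)$. After scaling $\gamma$ by a positive rational number, its determinant is $-1$ modulo norms. It is then isometric to $\operatorname{diag}(1,1,-1)$, so it has a self-dual $\Z[i]$-lattice. This gives a p.p.a.v.\ with CM by an order containing $i$. Its CM type is not induced from $\Q(i)$, the only quadratic subfield of $K$. So it is simple, and hence a Jacobian.
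\end{proof}

\begin{cor}\label{Shioda}
For all but finitely many CM hyperelliptic curves of genus $3$, every invariant of odd degree of the binary octic is zero. In particular, their Shioda invariants satisfy $J_3=J_5=J_7=J_9=0$.
\end{cor}

\begin{proof}
The substitution $x\mapsto-x$ changes the sign of the octic in \eqref{eq:Weng}. It preserves every invariant, because an invariant of degree $k$ has even weight $4k$.
\end{proof}

\begin{remark}
The absolute modular invariants proposed for the CM method in \cite[Section 5]{LG} are normalized by $D/(I_2^2I_3^3)$, where $D$ is the discriminant and the $I_k$ are Tsuyumine's invariants. They all have the factor $I_3$, so by Corollary~\ref{Shioda} they vanish at all but finitely many CM curves. On the family \eqref{eq:Weng} one should instead normalize $I_2,I_4,I_6,I_8,I_{10}$ by a quotient $D/J_0$ of degree $2$, where $J_0$ is an invariant of degree $12$ that does not vanish at the curve. The denominators are still powers of $D$.
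\end{remark}

\begin{remark}
Theorem~\ref{surface} does not assume that any Jacobian is simple. Apply the Andr\'e--Oort theorem to all the CM points of $\Hg_g$. We find that all but finitely many hyperelliptic special curves of $\Ag_3$ lie in the closure of \eqref{eq:Weng}, and that $\Ag_g$ contains only finitely many hyperelliptic special curves when $g\geq4$. We do not list those without a simple CM point.
\end{remark}

\end{document}
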